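\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{leme}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{coro}{Corollary}
\newtheorem{defi}{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\hh}{\mathsf h}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ber}{\operatorname{Ber}}
\newcommand{\wt}{\operatorname{wt}}

\begin{document}
\begin{center}
{\Large Cohomology of line bundles on flag supervarieties of general linear and orthosymplectic supergroups}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\section{Introduction}

For a complex reductive group $G$, the Borel-Weil-Bott theorem gives all the cohomology of a line bundle on $G/P$: at most one group survives, and it is simple. If $G$ is a supergroup, several groups can be non-zero and they are usually reducible. The problem is then to compute the polynomials
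$$K^{\lambda,\mu}_{G,P}(z)=\sum_i[\Gamma_i(G/P,\C_\lambda):L_\mu]\,z^i .$$
Here $\lambda$ is a character of the parabolic subgroup $P$, $L_\mu$ is a simple module, and $\Gamma_i(G/P,\C_\lambda)$ is dual to the $i$-th cohomology group of the line bundle attached to $-\lambda$.

Typical and generic weights were treated in \cite{P} and \cite{PS}. For $GL(m,n)$ with its distinguished Borel subgroup, the answer is given by the composition factors of Kac modules (\cite{Se}, \cite{B}). For orthosymplectic groups, Gruson and Serganova \cite{GS1} took a dominant $\lambda$ and a particular parabolic subgroup $Q_\lambda$. They expressed the number $K^{\lambda,\mu}_{G,Q_\lambda}(-1)$ as a signed count of paths, and deduced the characters of the simple modules. They found the individual cohomology groups on one supergrassmannian, but the passage to $G/Q_\lambda$ retained only the Euler characteristic, which is also the subject of \cite{GS2}.

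Individual groups have since been computed in special cases. Coulembier \cite{C} did this for $\mathfrak{osp}(m,2)$ and the exceptional superalgebras with the distinguished Borel subalgebra. The structure sheaf was treated in \cite{GGNW} for one family of parabolic subgroups and in \cite{SS1} for supergrassmannians, and some tautological bundles in \cite{Sam}. The general problem, even for line bundles, is described as largely open in \cite{SS2}; see \cite{GN} for a recent account.

In this paper we compute $K^{\lambda,\mu}_{G,P}(z)$ for $G=GL(m,n)$ and $G=SOSP(m,2n)$, for \emph{every} parabolic subgroup $P$ and \emph{every} character $\lambda$, dominant or not (Theorem~\ref{main}). Up to an explicit normalising factor, it is a product with one elementary factor for each cap of the weight diagram of $\mu$. For a Borel subgroup it is either zero or of the form $z^a\prod_i(1+z^{2r_i-1})$. Already in the setting of \cite{GS1} there are composition factors which the Euler characteristic does not see. For $GL(m,n)$ we deduce the multiplicities for all irreducible homogeneous vector bundles on all $G/P$ (Theorem~\ref{irr}). We do not determine the extensions between the composition factors, nor do we treat bundles on which the orthosymplectic factor of the Levi subgroup acts non-trivially.

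The method is the following. We write a line bundle as a word, that is, a product for parabolic induction of characters of very small groups. Relations in low rank, in the manner of Demazure and Penkov, bring the word to a normal form. We then remove the caps of $\mu$ one at a time by translation functors, as in \cite{B}, \cite{BS} and \cite{GS2}. The new point is that each functor sends a word to a \emph{direct sum} of shifts of a single word, so nothing is lost in a spectral sequence. The splitting is proved with the action of $\Ext^\bullet_G(\C,\C)$, a ring which was used for the structure sheaf in \cite{GGNW}.

Section 2 fixes the notations and Section 3 contains general facts on geometric induction. Section 4 establishes the relations between words, and Section 5 reduces the problem to the most atypical blocks. The recursion is carried out in Section 6 and solved in Section 7. Section 8 deals with bundles of higher rank.

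\section{Notations}

The supergroup $G$ is $GL(m,n)$ (type A), $SOSP(2m+1,2n)$ (type B) or $SOSP(2m,2n)$ (type D), and $V$ is its standard module. Weights are written in the usual basis, with $(\varepsilon_i,\varepsilon_i)=1=-(\delta_j,\delta_j)$. In type D, $\iota$ is the twist by the automorphism changing the sign of $\varepsilon_m$; in the other types $\iota$ is the identity. Modules are finite-dimensional, and the parity of a weight vector is determined by its weight. In type A we allow twists by half-integral powers of the Berezinian $\Ber$.

We work in the bounded derived category, which is a Krull-Schmidt category. We write $z^iX$ for $X[i]$, formally allowing $i\in\frac12\Z$, and $f(z)X$ for the corresponding direct sum. The coefficient of $z^i$ in $[X:L]$ is the multiplicity of $L$ in the $i$-th homology of $X$. Set
$$[r]=z^{r-1}+z^{r-3}+\dots+z^{1-r},\qquad [0]=0,\qquad \{r\}=z^{r-1/2}+z^{1/2-r}.$$

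A \emph{position} is an element of $\frac12+\Z$ in type B, of $\Z$ in type D, and of a fixed coset of $\Z$ in type A. A \emph{gap} is the midpoint of two consecutive positions. Whatever $P$ is, we label simple modules as in \cite[Sections 5, 6]{GS1}. The weight diagram $f_\mu$ has a symbol $>$ at each $(\mu+\rho,\varepsilon_i)$ and a symbol $<$ at each $(\mu+\rho,\delta_j)$, with absolute values in types B and D. Each pair $>,<$ at one position is replaced by a cross, and the remaining symbols form the \emph{core}. Only the \emph{tail position} ($\frac12$ in type B, $0$ in type D) can carry several symbols. In type B the diagram has a sign if the tail position carries crosses only. In type D it has the sign of $(\mu+\rho,\varepsilon_m)$ if the tail position is empty; otherwise $\iota L_\mu=L_\mu$.

\begin{defi} - A vertex is a position without core symbol, non-negative in types B and D. The crosses off the tail position are called ordinary. One cross at the tail position is also declared ordinary if the sign is $+$ in type B, or if there is no $>$ at $0$ in type D. The others are tail crosses.

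From right to left, join each ordinary cross to the nearest vertex on its right which is not yet the end of a cap: these are the ordinary caps. If there are $k$ tail crosses, join the first $2k$ unused vertices in consecutive pairs: these are the tail caps.
\end{defi}

Tail caps play the role of the dotted cups of \cite{ES}. We call a block \emph{core-free} if its core is empty or, in type D, is a single $>$ at $0$. These are the principal blocks of $GL(N,N)$, $SOSP(2N+1,2N)$, $SOSP(2N,2N)$ and $SOSP(2N+2,2N)$. The last two are said to have type $\mathrm D^0$ and $\mathrm D^2$.

\section{Geometric induction}

Up to conjugation and $\iota$, a parabolic subgroup $P$ is the stabiliser of a flag spanned by vectors of weights $\varepsilon_i$ and $\delta_j$, each family being taken in its natural order. Its Levi subgroup $H$ is a product of groups $GL(p,q)$ and, in types B and D, of one orthosymplectic group. A factor $SOSP(2,0)$ is regarded as $GL(1,0)$. Let $\mathfrak u$ be the nilradical, and let $\rho_{\mathfrak u}$ be the half sum of its even roots minus the half sum of its odd roots.

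Let $\Gamma(G/P,M)$ be the complex dual to the derived sections of $G\times_PM^*$. Its homology groups are the $\Gamma_i(G/P,M)$. We use the following standard facts (\cite{J}, \cite[Section 3]{GS1}).
\begin{itemize}
\item[(G1)] Induction is transitive and commutes with tensoring by $G$-modules. The module $\Gamma_0(G/P,M)$ is the maximal finite-dimensional quotient of $U(\mathfrak g)\otimes_{U(\mathfrak p)}M$.
\item[(G2)] $\Hom^\bullet_G(\Gamma(G/P,M),X)=\Hom^\bullet_P(M,X)$. Suppose that a central element of $\operatorname{Lie}H$, positive on $\mathfrak u$, acts on $M$ by a scalar $a$ and has eigenvalues at most $a$ on $X$. Then this space equals $\Hom^\bullet_H(M,X_a)$, where $X_a$ is the $a$-eigenspace.
\item[(G3)] Over $G_0$, the complex $\Gamma(G/P,M)$ is filtered by the complexes $\Gamma(G_0/P_0,M\otimes\Lambda^i(\mathfrak g_1/\mathfrak p_1))$.
\end{itemize}
If $H=GL(V')\times G''$, we put
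$$M\star M'=\Gamma(G/P,(M\boxtimes M')\otimes\C_{-\rho_{\mathfrak u}}).$$
This product is associative by (G1).

Let $C$ be the Casimir element. On $M\otimes V$ and $M\otimes V^*$ consider the operator $\Omega=\frac12(C-C\otimes1)$. For a gap $s$, let $F_sM$ be its generalised $s$-eigenspace in $M\otimes V$, and $E_sM$ its generalised $(-s)$-eigenspace in $M\otimes V^*$. These are exact biadjoint functors. In types B and D we have $E_s=F_{-s}$.

\begin{leme}\label{leib} - In type A, $F_s(M\star M')$ is filtered by $F_sM\star M'$ and $M\star F_sM'$, and similarly for $E_s$. In types B and D, $F_s(M\star M')$ is filtered, from subobject to quotient, by
$$F_sM\star M',\qquad M\star F_sM',\qquad E_{-s}M\star M'.$$
\end{leme}
\begin{proof} - The $P$-module $V$ is filtered by $V'$, the standard module of $G''$ and, in types B and D, $V'^*$. Apply (G1). By \cite[Lemma 4]{GS1} and the shift by $\rho_{\mathfrak u}$, the eigenvalue of $C$ on a product is the sum of its eigenvalues on the factors, up to a constant depending only on the groups.
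\end{proof}

Let $A_G=\Ext^\bullet_G(\C,\C)=S(\mathfrak g_1^*)^{G_0}$. We have $A_{GL(1,1)}=\C[x]$ with $\deg x=2$. Let $N=\min(m,n)$. Restriction to $GL(1,1)^N$ identifies $A_G$ with $\C[x_1,\dots,x_N]^{W_G}$ (see \cite{BKN}). Here $W_G$ is the symmetric group in type A, the Weyl group $D_N$ in type D with $m\le n$, and the Weyl group $B_N$ otherwise. Put
$$\pi_G(z)=\sum_{w\in W_G}z^{2l(w)},$$
and let $\pi_P$ be the product of these polynomials over the factors of $H$.

Let $p_i\in A_G$ be the $i$-th elementary symmetric function of the $x_j$ in type A, and of the $x_j^2$ in types B and D. Up to sign, the $p_i$ are coefficients of the characteristic polynomial of $\xi^2$ on $V_0$, for $\xi\in\mathfrak g_1$, so they are compatible with restriction. The ring $A_G$ acts on every complex, compatibly with $E_s$ and $F_s$. On a complex induced from $H$ it acts through $A_H$, by (G1) and (G2).

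Let $L$ be a simple module such that $\Ext^\bullet(L,L)$ is the polynomial ring on the images of homogeneous elements $q_1,\dots,q_N\in A_G$. In practice $q_i=p_i$. Put $\hh(X)=\Hom^\bullet(X,L)$.

\medskip\noindent{\bf Terminology} - A complex $X$ is \emph{$b$-free} if all its composition factors are isomorphic to $L$, the $q_i$ with $i>b$ act on $X$ by zero, and $\hh(X)$ is free over $\C[q_1,\dots,q_b]$.

\begin{leme}\label{kos} - A $b$-free complex is a direct sum of shifts of one complex, which depends only on $b$ and is $L$ if $b=N$. It is determined up to isomorphism by the Hilbert series of $\hh(X)$.
\end{leme}
\begin{proof} - Let $K_i$ be the fibre of $q_i:\C\to\C[\deg q_i]$, and let $K=\bigotimes_{i>b}K_i$. Then $\hh(K\otimes L)=\C[q_1,\dots,q_b]$ is generated by the canonical map $K\otimes L\to L$. For $i>b$ the map $K_i\otimes X\to X$ has a section, hence so does $K\otimes X\to X$. Therefore every morphism $X\to z^jL$ lifts to $z^jK\otimes L$. Lifting a homogeneous basis of $\hh(X)$, we get a morphism $X\to f(z)K\otimes L$ which is an isomorphism on $\hh$. Its cone is zero, since otherwise a simple quotient of its lowest homology group would give a non-zero element of $\hh$.
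\end{proof}

\section{Words}

Let $e_t$ and $d_t$ be the characters $t\varepsilon$ of $GL(1,0)$ and $-t\delta$ of $GL(0,1)$. We call them the \emph{letters} at the position $t$. For a gap $s$, let $T_s$ be the character $s(\varepsilon-\delta)$ of $GL(1,1)$, and let $I_s$ be the fibre of $x:T_s\to T_s[2]$. We call $T_s$ a \emph{black bead} and $I_s$ a \emph{white bead}. The Kac modules $\Delta^+_t=e_t\star d_t$ and $\Delta^-_t=d_t\star e_t$ are non-split extensions
\begin{equation}\label{ses}
0\to T_{t\mp1/2}\to\Delta^\pm_t\to T_{t\pm1/2}\to0 .
\end{equation}
Since $x$ is the Yoneda product of these two extensions,
\begin{equation}\label{cone}
I_{t\mp1/2}\simeq\operatorname{Cone}(\Delta^\pm_t\to\Delta^\mp_t),
\end{equation}
where the morphism factors through $T_{t\pm1/2}$. The class $x$ acts by zero on $\Delta_t^\pm$, which is induced from the torus. It also acts by zero on $I_s$, because $\Hom^\bullet(I_s,T_s)$ is $\C$ in degree $0$.

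A \emph{word} $w$ is a sequence of letters and beads, and $\Gamma(w)$ is their $\star$-product. In types B and D the product is followed by the trivial module of $SOSP(1,0)$ or $SOSP(0,0)$. The words without white beads describe the line bundles $\C_\lambda$ on those $G/Q$ whose Levi factors are $GL(1,0)$, $GL(0,1)$ or $GL(1,1)$: the entries are the components of $\hat w=\lambda+\rho_{\mathfrak u}$. In general we define $\hat w$ by treating white beads as black. With $\alpha$ running through the even roots of $\mathfrak u$, set
$$\ell(w)=\#\{(\hat w,\check\alpha)<0\}+\tfrac12\#\{(\hat w,\check\alpha)=0\}+\tfrac12\#\{\text{white beads}\}.$$
\emph{From now on a word written without $\Gamma$ stands for the complex $z^{-\ell(w)}\Gamma(w)$.}

The number $\ell(w)$ is a sum of contributions of single entries and of pairs of entries. They depend only on the signs of the positions and of their sums and differences. The contribution of two beads is constant, and it does not change if a bead is replaced by $\Delta^\pm_t$. So a relation between subwords can be substituted in a longer word. The exponent needs a correction only if an entry moves onto, off or across the position of another letter, or a letter moves across another bead.

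In types B and D, consider words all of whose positions are positive, except perhaps for beads in the gap $0$ or a single $e_0$. For them $\ell$ differs from its type A value by a constant, so the type A relations remain valid.

\begin{leme}\label{rel} - Let $\{a,\bar a\}=\{e,d\}$, and let $y$ be a bead of either colour.
\begin{itemize}
\item[(R1)] $a_ta_t=0$. A letter commutes with every bead and with every letter at another position.
\item[(R2)] $a_ty_{t-1/2}\simeq a_ty_{t+1/2}$ and $a_t\bar a_ta_t\simeq a_tI_{t\pm1/2}$.
\item[(R3)] In types B and D, at the end of a word, $d_{-t}\simeq d_t$ and $e_{-t}\simeq\iota e_t$. In type D, at the end of a word, $d_0=0$ and $d_0e_0\simeq I_{1/2}\simeq I_{-1/2}$.
\end{itemize}
\end{leme}
\begin{proof} - The relations between letters in (R1) and (R3) are the Borel-Weil-Bott theorem for $GL(2)$, $SO(3)$, $SOSP(1,2)$, $Sp(2)$ and $SO(2)$, and the simplicity of the typical Kac modules of $GL(1,1)$.

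For $e_tT_s$ and $T_se_t$ the supervariety is $\mathbb P^{1|1}$, and the filtration (G3) has two terms. It shows that both are modules with the character of the simple module
$$S^{t-s-1/2}V\otimes\Ber^{s+1/2}\ \ (t>s),\qquad S^{s-t-1/2}V^*\otimes\Ber^{s-1/2}\ \ (t<s).$$
For $s=t\pm\frac12$ this is $\Ber^t$. The letter $d_t$ is treated by exchanging parities. The product of a letter with $I_s$ is the fibre of $p_1$ acting on its product with $T_s$, so the same relations hold for white beads. The remaining relations follow from (\ref{cone}), because $e_t\Delta_t^+=d_t\Delta^-_t=0$, and $\Delta_0^+=0$ at the end of a word of type D.
\end{proof}

Let $\sigma=\pm1$. Applying (R2) to the second letter of $\Delta^\sigma_t$, and counting the contribution of the first letter to $\ell$, we get
\begin{equation}\label{slide}
\Delta^\sigma_t\,y_{t-1/2}\simeq z^\sigma\,\Delta^\sigma_t\,y_{t+1/2}.
\end{equation}

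By Lemma~\ref{leib}, in type A the complex $F_s\Gamma(w)$ is filtered by the complexes obtained by applying $F_s$ to one entry, and similarly for $E_s$. The functor $F_s$ sends $e_{s-1/2}$ to $e_{s+1/2}$ and $d_{s+1/2}$ to $d_{s-1/2}$, and $E_s$ does the reverse. Moreover $F_sT_s=e_{s+1/2}d_{s-1/2}$ and $E_sT_s=e_{s-1/2}d_{s+1/2}$. All other letters, and all beads in other gaps, are killed. In types B and D one adds the terms coming from the gap $-s$, and for $F_0$ in type B the term $\Gamma(w)$ itself.

\begin{leme}\label{far} - Fix finitely many simple modules in a core-free block. Let $c$ be a set of letters at distinct, sufficiently large positions. Let $J_cM$ be the product of $M$ with these letters, arranged so that they contribute $0$ to $\ell$ (in types B and D the $d$'s are moved to negative positions). Then $J_c$ sends each of the given modules to the simple module whose diagram is obtained by adding the core symbols of $c$. It is fully faithful on the triangulated category which they generate. In type A the same holds for large negative positions.
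\end{leme}
\begin{proof} - The first assertion is the typical lemma, see \cite[Lemmas 5 and 8]{GS1}. The top eigenspace of $J_cM$ is $M$, so the second follows from (G2). For the last one apply minus the supertranspose.
\end{proof}

\begin{leme}\label{beads} - Any two beads commute. In types B and D, $T_{-s}\simeq\iota T_s$ at the end of a word.
\end{leme}
\begin{proof} - Let $y,y'$ lie in gaps $s\ge s'$. If $y$ is white, then $e_{s+1/2}y$ is a word in letters by (R2), so $e_{s+1/2}yy'\simeq e_{s+1/2}y'y$. Move the letter far away by $F_{s+1},F_{s+2},\dots$ and remove it by Lemma~\ref{far}. If $y'$ is white, do the same on the left with $e_{s'-1/2}$.

Now let both beads be black, with $s\gg s'$. Put $t=s-\frac12$ and $t'=s'-\frac12$. By (G3), the products of a term of (\ref{ses}) at $t$ with a term of (\ref{ses}) at $t'$ are non-zero modules. So $T_sT_{s'}$ and $T_{s'}T_s$ are both images of non-zero homomorphisms $\Delta_t^+\Delta^+_{t'}\to\Delta^-_t\Delta^-_{t'}$; here we use (R1) to identify the two orders. The source is $e_te_{t'}d_{t'}d_t$, a highest weight module by (G1), and the target has the same character. Such a homomorphism is therefore unique up to a scalar, and $T_sT_{s'}\simeq T_{s'}T_s$.

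In the same way, for $SOSP(3,2)$ or $SOSP(2,2)$ and $s\gg0$, we have $\Delta^\pm_{-t}\simeq\iota\Delta^\mp_t$. So $T_s$ and $\iota T_{-s}$ are images of non-zero homomorphisms $\Delta^+_t\to\Delta^-_t$. The source is the highest weight module $e_td_{-t}$, and the two images are isomorphic.

For arbitrary $s>s'$ (resp. $s>0$), take $s^*\gg s$ and $c=e_{s^*-1/2}\cdots e_{s+1/2}$. By (R1) and (R2), $cT_s\simeq cT_{s^*}$. In types B and D, (R3) also gives $cT_{-s}\simeq cT_{-s^*}$. Hence $cT_sT_{s'}\simeq cT_{s'}T_s$ (resp. $cT_s\simeq\iota\, cT_{-s}$). Move the letters of $c$ far away and remove them as before.
\end{proof}

Let $w$ be a word without white beads. Let $w_t$ be the sequence of its letters at the position $t$. In types B and D we take $t\ge0$ and, for $t>0$, append the letters at $-t$ in reverse order. We say that $w$ is \emph{singular} if some $w_t$ has two consecutive letters of the same kind or if, in type D, $w_0$ ends with $d$.

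\begin{defi}\label{diag} - The diagram $f_w$ of a non-singular word is defined as follows.

$\bullet$ Each $T_s$ gives a black bead in the gap $s$ ($|s|$ in types B and D).

$\bullet$ If $w_t$ has length $2k+1$, put at $t$ the core symbol $>$ or $<$ according as $w_t$ begins with $e$ or $d$. Put $k$ white beads in the gap $t+\frac12$.

$\bullet$ If $w_t$ has length $2k>0$, put at $t$ an arrow $\sigma=+1$ or $-1$ according as $w_t$ begins with $e$ or $d$. Put $k-1$ white beads in the gap $t+\frac12$. For $t=0$ in type D, put instead $k$ white beads and no arrow.

Set $\ell^*(w)=\ell(w)+\frac12\sum\sigma(k-1)$, the sum being over the arrows. Let $\epsilon(w)$ be the number of entries $e_t$ and $T_s$ of $w$ with negative index.
\end{defi}

We regard any such diagram as a word, reading $>$, $<$ and an arrow $\sigma$ as $e_t$, $d_t$ and $\Delta^\sigma_t$. The order of these factors is irrelevant by (R1) and Lemma~\ref{beads}.

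\begin{leme}\label{normal} - If $w$ is singular then $\Gamma(w)=0$. Otherwise $\Gamma(w)\simeq z^{\ell^*(w)}\iota^{\epsilon(w)}f_w$.
\end{leme}
\begin{proof} - Use (R1), (R3) and Lemma~\ref{beads} to change signs and to assemble the $w_t$. Then shorten $w_t$ by applying (R2) repeatedly to its last three letters. Each step changes the contribution to $\ell$ of the preceding letters of $w_t$ by half the difference between their numbers of $e$'s and $d$'s. This is $0$ for odd length and $\sigma/2$ for even length. For $w_0$ in type D use (R3) instead; there the contribution of the preceding letters does not change.
\end{proof}

\section{Reduction to the most atypical case}

In a core-free block of type B or $\mathrm D^2$, let $t_0$ be the first vertex. If $\mu$ has an ordinary cross at $t_0$, define $\mu^\sharp$ by turning it into a tail cross. Otherwise define $\mu^\sharp$ by turning a tail cross into an ordinary cross at $t_0$, and put $\mu^\sharp=\mu$ if there is no tail cross.

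The action of translation functors on simple modules is known. For type A see \cite{B} and \cite{BS}. For types B and D see \cite[Section 6 and Lemmas 11, 17, 19, 28, 32]{GS1} and \cite{GS2}; a complete description is in \cite{HNS}. We need the following cases.

\begin{prop}\label{known} - (a) In an atypical block, let $t$ carry a core symbol and let $t+1$ be a vertex, with $t\neq0$ in type D. Then $F_{t+1/2}$ (for $>$) or $E_{t+1/2}$ (for $<$) is an equivalence of blocks. It exchanges the core symbol with the vertex and preserves the caps, as well as the sign in type D.

(b) In a core-free block, let $t$ and $t+1$ be vertices. If they are not joined by an ordinary cap of $\mu$, then $E_{t+1/2}L_\mu=0$. If they are, then $E_{t+1/2}L_\mu=L_{\mu'}$, where $\mu'$ is obtained by replacing this cap and its cross by the symbols $>,<$. In type D the sign, if any, is preserved.

(c) In a core-free block of type B, $F_0L_\mu=L_{\mu^\sharp}$. In type $\mathrm D^2$, $E_{1/2}F_{1/2}L_\mu=L_\mu\oplus L_{\mu^\sharp}$.
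\end{prop}

\begin{leme}\label{switch} - In a core-free block of type $\mathrm D^2$, the identity functor is a direct summand of $E_{1/2}F_{1/2}$.
\end{leme}
\begin{proof} - The composite of the adjunction maps $M\to E_{1/2}F_{1/2}M\to M$ is the partial supertrace over $V$ of the projector onto $F_{1/2}M$. This projector is a polynomial in $\Omega$, and the partial supertraces of the powers of $\Omega$ are central in $U(\mathfrak g)$. So the composite has a single eigenvalue, which can be computed on the trivial module. There it equals $\operatorname{sdim}V=2\ne0$.
\end{proof}

Let $S$ be the complementary summand in type $\mathrm D^2$, and let $S=F_0$ in type B. In both cases $S$ is exact and $SL_\mu=L_{\mu^\sharp}$.

For a diagram $g$, let $\bar g$ be obtained by deleting the core symbols, except $>$ at $0$ in type D, and closing up the vertices. Define $\bar\mu$ in the same way.

\begin{leme}\label{core} - An atypical diagram $g$ is sent to $J_c\bar g$ by a composition of the equivalences of Proposition~\ref{known}(a). If $\mu$ has the same core as $g$, then $[g:L_\mu]=[\bar g:L_{\bar\mu}]$.
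\end{leme}
\begin{proof} - We check that each equivalence exchanges the core letter at $t$ with the vertex $t+1$ and its arrow, without shift. First move the beads of the gap $t+\frac12$ to $t-\frac12$ by (R2). If there is no arrow, the claim is clear. Otherwise order the three letters as $e_t\Delta^+_{t+1}$, $\Delta^-_{t+1}e_t$, $d_t\Delta^-_{t+1}$ or $\Delta^+_{t+1}d_t$. One of the two terms given by Lemma~\ref{leib} vanishes by (R1). The other is the required word, and it has the same $\ell$. Now move the core far to the right and apply Lemma~\ref{far}.
\end{proof}

A diagram consisting only of core symbols is a typical simple module \cite{P}. In type D its sign, if it has one, is positive.

\medskip\noindent{\bf Terminology} - A diagram $g$ is \emph{flat} if it has no arrows and all the beads of $\bar g$ lie in one gap. In types B and D this must be the gap $0$ or $\frac12$ respectively.

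\begin{leme}\label{flat} - Let $g$ be flat, with $N$ beads of which $b$ are black. Then all composition factors of $g$ are isomorphic to one module $L$. Unless $\bar g$ has type $\mathrm D^0$, we have $\Ext^\bullet(L,L)=\C[p_1,\dots,p_N]$, the complex $g$ is $b$-free, and $\hh(g)$ is a shift of $\C[x_1,\dots,x_b]$.
\end{leme}
\begin{proof} - The case $N=0$ is clear. By Lemmas~\ref{core} and \ref{far} we may assume that $g$ is core-free. Let $s$ be the gap of the beads. Then $E_{s'}g=0$ for all $s'\ne s$, where $s'>0$ in types B and D. By Proposition~\ref{known}(b), a composition factor has no ordinary cap of length one over such a gap. In type A this forces all its caps to be nested around $s$. In the other types it forces the factor to be trivial. So $L$ is unique and one-dimensional. Except in type $\mathrm D^0$, the word $T_s\cdots T_s$ (followed by $e_0$ in type $\mathrm D^2$) is the line bundle of the character $L$, so (G2) computes $\hh(g)$. Finally $p_i$ acts by zero for $i>b$, since $x$ acts by zero on a white bead.
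\end{proof}

We now refine $P$ to a parabolic subgroup $Q\subset P$. In each factor $GL(p,q)$, $SOSP(2p+1,2q)$ or $SOSP(2p,2q)$ of $H$, take first $|p-q|$ blocks of rank one and then $\min(p,q)$ blocks $GL(1,1)$. For $SOSP(2p,2q)$ with $p>q$, put one of the blocks of rank one last. The following lemma is essentially contained in \cite{GGNW}.

\begin{leme}\label{refine} - For any character $\lambda$ of $P$, $\Gamma(G/Q,\C_\lambda)\simeq\pi_P(z)\,\Gamma(G/P,\C_\lambda)$.
\end{leme}
\begin{proof} - By (G1) we may assume that $P=G$ and $\lambda=0$. The entries of $\rho_{\mathfrak u}$ are then letters at consecutive positions and black beads in a gap adjacent to them. In types B and D this gap is $0$ or $\pm\frac12$. So the diagram is flat. The trivial module occurs in $\Gamma_0$, hence it is the only composition factor. By (G2), $\hh=\C[x_1,\dots,x_N]$. This is free over $A_G$, with generators counted by $\pi_G$. Apply Lemma~\ref{kos} with $b=N$, the $q_i$ being generators of $A_G$.
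\end{proof}

\section{Recursion}

Let $g$ be a core-free diagram. Let $t$ and $t'=t+1$ be vertices, and let $s=t+\frac12$. Let $\sigma,\tau\in\{0,\pm1\}$ be the arrows at $t$ and $t'$, where $0$ means no arrow. Let $j$ be the number of beads in the gap $s$. We consider two situations.

\smallskip
\emph{Ordinary cap.} Here $\Phi=E_s$, and $u$ is the part of $g$ at $t,s,t'$, regarded as a word of type A. Put $k=0$, $\sigma'=\sigma$ and $r=j$.

\emph{Tail cap.} Here the type is B or $\mathrm D^2$, $t=t_0$, $\Phi=E_sS$, and $u$ is the part of $g$ at positions up to $t'$. Let $k$ be the number of beads to the left of $t$. Put $\sigma'=-\sigma$ and $r=j+2k+|\sigma|$.

\begin{defi}\label{weight} - The weight of the cap, and its effect on these $j+k$ beads, are given by the following table.
$$\begin{array}{cl|c|l}
&\text{case}&\wt&\text{effect}\\ \hline
1&\text{exactly one of $\sigma',\tau$ is non-zero}&z^{(\tau-\sigma')r}&\text{none}\\
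2&\tau=-\sigma'\neq0&z^{\tau(r+1/2)}&\text{add a white bead}\\
3&\tau=\sigma'\ne0&0&\\
4&\tau=\sigma'=0,\ \text{some bead is white}&\{r\}&\text{remove a white bead}\\
5&\tau=\sigma'=0,\ \text{no bead is white}&[r]&\text{remove a black bead}
\end{array}$$
\end{defi}

Let $u'$ be the flat diagram formed by $e_t$, $d_{t'}$ and the resulting beads, together with $e_0$ for a tail cap of type D. By (R2) it does not matter in which of the gaps adjacent to $t$ or $t'$ these beads lie. Below, $\hh$ refers to the composition factor of $u'$.

\begin{prop}\label{rec} - $\Phi u\simeq\wt\cdot u'$.
\end{prop}

Let $v$ be the rest of $g$. Then
\begin{equation}\label{local}
\Phi(v\star u)\simeq v\star\Phi u .
\end{equation}
This follows from Lemma~\ref{leib} for $E_s$, $E_sF_0$ and $E_sE_{1/2}F_{1/2}$. For $E_sS$ in type $\mathrm D^2$ it then follows by the Krull-Schmidt theorem. So Proposition~\ref{rec} computes $\Phi g$. Its proof occupies the next four lemmas.

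\begin{leme}\label{ord} - Cases 1, 2 and 3 hold for an ordinary cap.
\end{leme}
\begin{proof} - By (\ref{slide}), move the $j$ beads out of the gap $s$ across an arrow. This gives a factor $z^{-\sigma j}$ or $z^{\tau j}$. After applying $E_s$ they return across a core letter with no factor. So we may assume $j=0$.

With one arrow, $E_s$ changes one letter and gives $e_td_{t'}$. With two arrows, Lemma~\ref{leib} gives two terms. For $\Delta^+_{t'}\Delta^+_t$ and $\Delta^-_t\Delta^-_{t'}$ both vanish by (R1). In the remaining cases one term survives:
$$E_s(d_te_te_{t'}d_{t'})=z^{1/2}\,d_{t'}e_te_{t'}d_{t'},\qquad E_s(e_td_td_{t'}e_{t'})=z^{-1/2}\,e_td_td_{t'}e_t .$$
By (R1) and (R2), both words on the right are isomorphic to $e_td_{t'}I_s$.
\end{proof}

\begin{leme}\label{split} - In either situation, if case 1 holds for all $u$, then cases 4 and 5 hold.
\end{leme}
\begin{proof} - \emph{Case 4.} Let $b$ be the number of black beads. Choose a white bead, and replace it by $\Delta^\pm$ at the vertex immediately on its right. This gives two words $u^\pm$. By (\ref{cone}) there is a triangle $u^+\to u^-\to z^{1/2}u$, and case 1 gives $\Phi u^\pm\simeq z^{\pm(r-1)}u'$. We claim that the induced map
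$$\phi:\hh(\Phi u^-)\to\hh(\Phi u^+)$$
is zero.

If $r=1$, the morphism $\Phi u^+\to\Phi u^-$ factors through the image under $\Phi$ of a word whose only bead is $T_{s+1}$. This image is zero.

Let $r>1$. The ring $R=\C[x_1,\dots,x_b]$ acts on $u^\pm$ through the black beads, and $\phi$ is $R$-linear. This action extends that of $\C[p_1,\dots,p_b]$, because $x$ acts by zero on the other factors. By Lemma~\ref{flat}, both modules are free over $\C[p_1,\dots,p_b]$. So they are maximal Cohen-Macaulay $R$-modules, hence free over $R$. By their Hilbert series they have rank one, and the generator of the source has degree $2r-2$ less than the generator of the target. As $\phi$ preserves degrees, $\phi=0$.

It follows that $\hh(\Phi u)$ is an extension of two free modules, with the Hilbert series of $\hh(\{r\}u')$. The $p_i$ with $i>b$ act by zero on $u$, hence on $\Phi u$. Thus $\Phi u$ is $b$-free, and Lemma~\ref{kos} applies.

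\emph{Case 5.} If $r=0$ then $\Phi u=0$. We proceed by induction on $r$. If $j>0$, apply to one bead the sequence $0\to T_s\to\Delta^+_{t'}\to T_{s+1}\to0$. If $j=0$, use $0\to T_{t-1/2}\to\Delta^+_t\to T_s\to0$ instead. By case 1, (\ref{local}) and the induction hypothesis, we obtain a triangle
$$\Phi u\to z^{r-1}u'\to[r-1]\,u' .$$
The degrees occurring in $\hh$ of the last two terms have opposite parities. So $\hh(\Phi u)$ is an extension of two free modules. Since $z^{r-1}+z^{-1}[r-1]=[r]$, Lemma~\ref{kos} gives the result.
\end{proof}

This settles ordinary caps. For a tail cap, let $Y$ be the product of the $k$ beads to the left of $t_0$.

\begin{leme}\label{tailB} - Cases 1, 2 and 3 hold for a tail cap of type B.
\end{leme}
\begin{proof} - The one-letter words $e_{\pm1/2}$ and $d_{\pm1/2}$ are trivial modules of $SO(3)$ and $SOSP(1,2)$, and $S$ kills them. So Lemma~\ref{leib} leaves one term in $S\Delta^\sigma_{1/2}$, and by (R3) it is $z^\sigma\Delta^{-\sigma}_{1/2}$. Moving $Y$ across the arrow and back by (\ref{slide}), we get
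$$S(\Delta^\sigma_{1/2}Y)\simeq z^{\sigma(2k+1)}\Delta^{-\sigma}_{1/2}Y .$$
With Lemma~\ref{ord}, this settles the cases where $\sigma\ne0$.

Let $\sigma=0$ and $\tau\neq0$. By (\ref{slide}) we may assume $j=0$, at the cost of $z^{\tau j}$. By (R3), $u\simeq e_{3\tau/2}d_{3\tau/2}Y$. The complex $E_1SY$ is filtered by words which have exactly one letter at $\pm\frac32$, namely a $d$. Hence $d_{3\tau/2}\star E_1SY=0$. So in computing $E_1Su$ only one term remains, in which $e_{3\tau/2}$ becomes $e_{\tau/2}$.

It remains to show that $e_{\tau/2}\star SY\simeq z^{2\tau k}e_{\tau/2}\star Y$. We have $S(e_{\pm1/2}Y)=0$, as one sees by (R3) and by moving $Y$ to the gap $1$. The two non-zero terms in Lemma~\ref{leib} therefore cancel:
$$e_{\tau/2}\star SY\simeq z^{-\tau}\,e_{-\tau/2}\star Y .$$
Finally $e_{-\tau/2}\star Y\simeq z^{\tau(2k+1)}e_{\tau/2}\star Y$, by (R3) and the definition of $\ell$.
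\end{proof}

\begin{leme}\label{tailD} - Cases 1, 2 and 3 hold for a tail cap of type $\mathrm D^2$.
\end{leme}
\begin{proof} - Put $\Psi=E_{1/2}F_{1/2}$, so that $E_s\Psi u=E_su\oplus\Phi u$. The summand $E_su$ is known by the ordinary case. For a product $Z$ of beads, let $Z_{s'}$ denote these beads placed in the gap $s'$. By (R2),
\begin{equation}\label{back}
E_{1/2}(Z_{1/2}e_1)\simeq Z_{3/2}e_0 .
\end{equation}

Let $\sigma\ne0$. Write $\Delta^+_1e_0\simeq e_1d_{-1}e_0$ and $\Delta^-_1e_0=d_1e_1e_0$. On applying $F_{1/2}$, the terms in which $e_0$ changes are singular. In the remaining term the letter $d$ moves to $0$. So
$$F_{1/2}(\Delta^\sigma_1e_0)\simeq z^{\sigma/2}e_1d_0e_0\simeq z^{\sigma/2}I_{1/2}e_1 .$$
By (\ref{slide}) and (\ref{back}), $\Psi u$ is $z^{\sigma(k+1/2)}$ times a diagram with no arrow at $1$. This diagram has $j+k+1$ beads in the gap $s$, the new one being white. By the ordinary case, $E_s\Psi u$ is $u'$ multiplied by
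\begin{align*}
z^{\sigma(k+1/2)}\{j+k+1\}&=z^{-\sigma j}+z^{\sigma(j+2k+1)}&&\text{if }\tau=0,\\
z^{\sigma(k+1/2)+\tau(j+k+1)}&=z^{\tau(j+1/2)}&&\text{if }\tau=-\sigma,\\
z^{\sigma(k+1/2)+\tau(j+k+1)}&=z^{\tau(j+2k+3/2)}&&\text{if }\tau=\sigma,
\end{align*}
where for $\tau\neq0$ the diagram $u'$ includes the new white bead. Cancelling $E_su$ gives the result.

Let $\sigma=0$ and $\tau\ne0$. By (R2), $Y_{1/2}e_0\simeq Y_{-1/2}e_0$. Regard this word as induced from a general linear group. Then Lemma~\ref{leib} gives two terms for $F_{1/2}(Ye_0)$, namely $z^{-k}Y_{-1/2}e_1$ and $z^kY_{1/2}e_{-1}$. By (R3), Lemma~\ref{beads} and (\ref{back}), $\Psi(Ye_0)$ is an extension of the two complexes $z^{\pm k}Y_{3/2}e_0$. (The twists by $\iota$ disappear, since words ending in $e_0$ are $\iota$-invariant.) Thus $E_s\Psi u$ is an extension of $z^{\tau j}u'$ and $z^{\tau(j+2k)}u'$. The exponents have the same parity, so $\hh(E_s\Psi u)$ is an extension of two free modules. As in Lemma~\ref{split}, $E_s\Psi u$ is $b$-free, where $b$ is the number of black beads. By Lemma~\ref{kos} it is the direct sum of the two terms. Cancel $E_su=z^{\tau j}u'$.
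\end{proof}

Lemmas~\ref{ord}--\ref{tailD} prove Proposition~\ref{rec}.

\section{Combinatorial formula for $K^{\lambda,\mu}_{G,P}(z)$}

Let $P$ be any parabolic subgroup and $\lambda$ any character of $P$. Let $Q\subset P$ be as in Lemma~\ref{refine}, and let $w$ be the word of $\C_\lambda$ on $G/Q$. If $w$ is not singular and $f_w$ has the same core as $f_\mu$, draw the caps of $\mu$ on $f_w$.

Treat the caps one at a time: first the ordinary caps, each after those lying under it, and then the tail caps from left to right. For the current cap $\gamma$, let $\sigma$ and $\tau$ be the arrows at its left and right ends. Let $j$ be the number of beads under it and, for a tail cap, let $k$ be the number of beads on its left. Definition~\ref{weight} gives a weight $\wt(\gamma)$ and modifies these beads, a new bead being placed under $\gamma$.

\begin{theo}\label{main} - Let $G$ be $GL(m,n)$ or $SOSP(m,2n)$. The polynomial $K^{\lambda,\mu}_{G,P}(z)$ is zero if $w$ is singular, if the cores of $f_w$ and $f_\mu$ differ, or if, in type D, $f_\mu$ has a sign different from $(-1)^{\epsilon(w)}$. In all other cases
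$$K^{\lambda,\mu}_{G,P}(z)=\frac{z^{\ell^*(w)}}{\pi_P(z)}\prod_{\gamma}\wt(\gamma),$$
where $\gamma$ runs through the caps of $\mu$.
\end{theo}
\begin{proof} - By Lemmas~\ref{refine} and \ref{normal}, it suffices to compute $[g:L_\mu]$ for a diagram $g$. It is zero if the cores differ, since the central characters then differ. Assume that the cores agree, and use induction on the number of caps. If there is none, $g$ is a typical simple module, and the assertion is clear. Otherwise we may assume that $g$ is core-free, by Lemma~\ref{core}. The first cap then joins two adjacent vertices $s\pm\frac12$.

If this cap is ordinary, Proposition~\ref{known}(b) gives $[g:L_\mu]=[E_sg:L_{\mu'}]$. If it is a tail cap, then $\mu$ has no ordinary caps, the type is B or $\mathrm D^2$, and the cap joins $t_0$ to $t_0+1$. It is an ordinary cap of $\mu^\sharp$, so
$$[g:L_\mu]=[Sg:L_{\mu^\sharp}]=[E_sSg:L_{(\mu^\sharp)'}].$$
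In both cases the new weight has the same caps as $\mu$, except the first. By Proposition~\ref{rec} and (\ref{local}), $\Phi g$ is $\wt(\gamma)$ times the modified diagram, and the induction hypothesis applies.

If $f_\mu$ has a sign in type D, every step preserves it, while the typical module reached at the end is positive. This gives the condition on signs.
\end{proof}

For dominant $\lambda$ and $P=Q_\lambda$, the value at $z=-1$ is the number computed in \cite[Theorem 3]{GS1}. For a Borel subgroup there are no black beads and $\pi_P=1$, so we obtain the following.

\begin{coro} - Let $B$ be any Borel subgroup and $\lambda$ any integral weight. Then $K^{\lambda,\mu}_{G,B}(z)$ is either zero or a power of $z$ times $\prod(1+z^{2r-1})$. The product is over the caps of $\mu$ with no arrow at either end, and $r$ is as in Definition~\ref{weight}.
\end{coro}

{\bf Example 1.} Let $G=SOSP(6,4)$ and $\lambda=(2,1,0|2,1)$ in the notation of \cite{GS1}, so that $Q_\lambda=B$. The word is $e_2d_{-2}e_1d_{-1}e_0$. It has $\ell^*=0$ and arrows $+1$ at $1$ and $2$. The trivial module has the tail caps $(1,2)$ and $(3,4)$, of weights $z^{3/2}$ and $\{2\}$. Hence
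$$K^{\lambda,0}_{G,B}(z)=1+z^3 .$$
These two composition factors cancel in the Euler characteristic.

{\bf Example 2.} Let $G=GL(N+1,N)$, and let $B$ correspond to the order $\varepsilon_1,\delta_1,\dots,\delta_N,\varepsilon_{N+1}$. The diagram of $\lambda=0$ has one core symbol and $N$ white beads. Only the trivial module occurs, with polynomial $\prod_{i=1}^N(1+z^{2i-1})$.

{\bf Example 3.} Let $G=GL(2,2)$, with the order $\varepsilon_1,\delta_1,\delta_2,\varepsilon_2$. The word of $\lambda=0$ is $\Delta^+_{-1/2}\Delta^-_{1/2}$, and $\ell^*=1$. The trivial module has polynomial $1+z$. Three other simple modules, of dimensions $1$, $1$ and $14$, have polynomial $z$.

\section{Irreducible vector bundles}

For a dominant weight $\nu$ of $GL(p,q)$, let $w_\nu$ be the diagram which has the core of $\nu$ and one black bead immediately to the right of each cross. Put $C_{\nu\kappa}(z)=[w_\nu:L_\kappa]$. By Theorem~\ref{main} this is a product of factors $[r]$.

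\begin{leme}\label{ss} - The matrix $C$ is unitriangular, and $w_\nu\simeq\bigoplus_\kappa C_{\nu\kappa}(z)L_\kappa$.
\end{leme}
\begin{proof} - By Lemmas~\ref{core} and \ref{far} we may assume that the core is empty. If $C_{\nu\kappa}\neq0$, each cap of $\kappa$ removes a bead lying under it. So $\kappa$ is obtained from $\nu$ by moving crosses to the left. For $\kappa=\nu$ all the weights equal $[1]=1$.

Let $|\kappa|$ be the sum of the positions of the crosses, and call the number of caps of $\kappa$ above a gap its depth. The exponents in $C_{\nu\kappa}$ are congruent to $\sum_\gamma(r_\gamma-1)$ modulo $2$. This number is the sum of the depths of the beads, minus the sum of the depths of the gaps immediately to the right of the crosses of $\kappa$. Under a cap, the depth changes by $\pm1$ at each vertex. Pairing each cap with the bead it removes, we see that the exponents are congruent to $|\nu|-|\kappa|$.

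By \cite[Section 4]{B}, $\Ext^i(L_\kappa,L_{\kappa'})=0$ unless $i\equiv|\kappa|-|\kappa'|\pmod2$. So there are no morphisms of degree one between the shifted composition factors of $w_\nu$, and $w_\nu$ is their direct sum.
\end{proof}

\begin{theo}\label{irr} - Let $M$ be a simple $P$-module on which the orthosymplectic factor of $H$, if any, acts trivially. Write $M\otimes\C_{\rho_{\mathfrak u}}=L_{\nu_1}\boxtimes\dots\boxtimes L_{\nu_l}\boxtimes\C$, where the last factor is omitted in type A. Then
$$[\Gamma(G/P,M):L_\mu]=\sum_{\kappa_1,\dots,\kappa_l}\ \prod_{i=1}^l(C^{-1})_{\nu_i\kappa_i}\cdot[\,w_{\kappa_1}\star\dots\star w_{\kappa_l}\star\C:L_\mu\,].$$
The sum is finite, and each multiplicity on the right is given by Theorem~\ref{main}.
\end{theo}
\begin{proof} - The product of the $w_{\kappa_i}$ with $\C$ is a shift of the cohomology of a line bundle, so Theorem~\ref{main} applies to it. The multiplicity of $L_\mu$ is zero if some bead is far from the caps of $\mu$, so it is non-zero for only finitely many tuples. By Lemma~\ref{ss} these multiplicities are obtained from the $[L_{\kappa_1}\star\dots\star L_{\kappa_l}\star\C:L_\mu]$ by applying the matrix $C$ in each variable. By positivity, the latter also vanish for all but finitely many tuples. It remains to invert $C$.
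\end{proof}

\section{Appendix: index of definitions and notations}

\noindent - Position, gap, vertex, ordinary cap, tail cap, core-free block, $[r]$, $\{r\}$: Section 2.

\noindent - $\star$, $E_s$, $F_s$, $p_i$, $\pi_P$, $\hh$, $b$-free complex: Section 3.

\noindent - Letter, bead, word, $\ell(w)$: Section 4. Arrow, $f_w$, $\ell^*(w)$, $\epsilon(w)$: Definition~\ref{diag}.

\noindent - $\mu^\sharp$, $S$, flat diagram, the subgroup $Q$: Section 5. Weight of a cap: Definition~\ref{weight}.

\end{document}
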